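\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ddiv}{div}

\title[Finite abelian groups on rationally connected varieties]{Finite abelian groups acting on rationally connected varieties: A bound independent of the dimension}
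\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite abelian group with invariant factors $d_1,\dots,d_s$. It is known that $G$ acts faithfully on a rationally connected variety of dimension less than $s$ if $\sum 1/d_i\geq1$. We prove the converse up to an absolute constant: there is no such action if $\sum 1/d_i\leq10^{-12}$. Under the same assumption, every faithful action of $G$ on a rationally connected variety of dimension $s$ is birational to a diagonal action on $\PP^s$. In particular, the largest $d$ such that $(\ZZ/d)^{n+1}$ acts faithfully on a rationally connected $n$-fold grows linearly with $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are irreducible and defined over $\CC$.

A finite abelian group of rank $n$ acts diagonally on $\PP^n$. Groups of larger rank can also act on rationally connected $n$-folds, and one would like to know which groups these are. The answer for $n=2$ is due to Blanc \cite{Bl07}. The case $n=3$ was taken up in \cite{Lo24}, continued in \cite{LPZ25,Lo26a}, and finished in \cite{Lo26b}. To state the result, write
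\[
G\simeq\ZZ/d_1\times\dots\times\ZZ/d_s,\qquad 1<d_1\mid\dots\mid d_s .
\]

\begin{thm}[\cite{Lo26b}]\label{thm-loginov}
If $\sum 1/d_i\geq s-n$, then $G$ acts faithfully on a rationally connected variety of dimension $n$. For $n\leq3$, the converse holds.
\end{thm}

\begin{question}[\cite{Lo26b}]\label{question}
Does the converse hold in every dimension?
\end{question}

Two kinds of results are available in arbitrary dimension. The first treats one prime at a time. Koll\'ar and Zhuang \cite{KZ24} bound the rank of abelian $p$-groups, which answers Question~\ref{question} for $(\ZZ/p)^s$. If $(\ZZ/d)^{n+1}$ acts faithfully on a rationally connected $n$-fold, their results show that $d$ divides $\prod_p p^{\lfloor n/(p-1)\rfloor}$. This number is at least $(n+1)!$, whereas the expected bound is $d\leq n+1$.

The second kind of result says that an action of a group of rank $n$ with sufficiently large invariant factors forces rationality or a toric structure; see \cite{Xu18,Mo20}. These results rest on boundedness theorems for Fano varieties such as \cite{B21}, and ``sufficiently large'' depends on $n$ in an unspecified way.

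We show that the sum $\sum1/d_i$ controls both phenomena, for all finite abelian groups and uniformly in the dimension. Call the action of $G\subset\Bir(X)$ \emph{diagonalizable} if $\CC(X)$ is generated by $\dim X$ eigenfunctions of $G$. Equivalently, $X$ is $G$-birational to a projective space with a diagonal action.

\begin{thm}\label{thm-main}
Let $X$ be a rationally connected variety of dimension $n$, and let $G\subset\Bir(X)$ be a finite abelian group of rank $s\geq n$. Assume that its $n$ largest invariant factors satisfy
\[
\frac1{d_{s-n+1}}+\dots+\frac1{d_s}\leq10^{-12}.
\]
Then the action of $G$ is diagonalizable. In particular, $s=n$ and $X$ is rational.
\end{thm}

Question~\ref{question} predicts that $G$ can act in dimension smaller than its rank exactly when $\sum1/d_i\geq1$. We obtain this up to an absolute constant.

\begin{corollary}\label{cor-rank}
If a finite abelian group of rank $s$ acts faithfully on a rationally connected variety of dimension less than $s$, then $\sum1/d_i>10^{-12}$.
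\end{corollary}

\begin{corollary}\label{cor-power}
If $(\ZZ/d)^s$ acts faithfully on a rationally connected variety of dimension $n$, where $1\leq n<s$, then $d^s<(10^{12}n)^n$. In particular, $d<10^{12}n$.
\end{corollary}

\begin{corollary}\label{cor-cremona}
Let $G$ be a finite abelian group of rank $n$ with $\sum1/d_i\leq10^{-12}$. Then a rationally connected $n$-fold $X$ is rational if and only if $G$ embeds into $\Bir(X)$. The subgroups of $\Cr_n(\CC)=\Bir(\PP^n)$ isomorphic to $G$ form one conjugacy class.
\end{corollary}

Apart from the value of the constant, these statements are optimal.

\begin{example}
The Fermat hypersurface of degree $n+1$ in $\PP^{n+1}$ is rationally connected and has a faithful action of $(\ZZ/(n+1))^{n+1}$. The double cover of $\PP^n$ branched along the Fermat hypersurface of degree $2n$ is rationally connected, and it is not rational for $n\geq3$; see \cite{Is80,Pu89}. It has a faithful action of $(\ZZ/2n)^n$. Hence $10^{-12}$ cannot be replaced by $1/2$ in Theorem~\ref{thm-main} for any $n\geq3$.
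\end{example}

We do not settle Question~\ref{question}. Our constant has not been optimized, but the method is not sharp. Nor do we prove a lower bound for $\sum1/d_i$ proportional to $s-n$.

\subsubsection*{Our approach}
We look for an invariant fibration by rational curves and then argue by induction. We work on a general fiber $Y$ of a $G$-Mori fiber space and use two tools.

The first tool is developed in Sections~\ref{sec-centers} and~\ref{sec-fibrations}. If all invariant fibrations of a polarized variety have fibers of large degree, then a divisor of small degree has an lc center of dimension at most one through a general point. The estimate does not involve the dimension of the variety. It may be compared with the fibration theorem of Hwang and Keum \cite{HK03}. For toric varieties it is of the same nature as the subspace flatness problem for convex bodies \cite{KL88,RR23}.

We cut down lc centers as in \cite{AS95}, but halve the dimension at each step. The centers come from minimizing a local version of the $H$-functional of \cite{DS20,HL24}, and the convexity argument follows \cite{XZ21,BLXZ23}. The idea of producing lc centers from such a functional is not ours: as we recall, it is the method of OpenAI's 2026 preprint on Fujita's freeness conjecture. No result of that preprint is used. What matters here is that at generic points the centers are canonical, and therefore form an invariant fibration.

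The second tool, in Section~\ref{sec-short}, comes from the geometry of numbers. If an abelian group is large compared with the degree of a variety, then some nontrivial element $g$ has eigenvalues close to $1$ on all eigenfunctions of small degree.

In Section~\ref{sec-proofs}, we apply the first tool to $Y/\langle g\rangle$. If we could cut out a general point there, Nadel vanishing would produce every eigenvalue of $g$, contrary to its choice. So the process stops at a curve of small degree. Section~\ref{sec-curves} shows that this curve is rational.

\section{Preliminaries}

We follow \cite{KM98} for the terminology of pairs and of the minimal model program, and we allow real coefficients.

\subsection{Finite abelian groups}
As in \cite{Lo26b}, let $\tau_r(G)$ be the least index of a subgroup of $G$ generated by $r$ elements. Thus $\tau_r(G)=d_1\cdots d_{s-r}$ for $r<s$, and $\tau_r(G)=1$ for $r\geq s$. For a subgroup $K\subset G$, lifting generators from $G/K$ gives
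\begin{equation}\label{eq-tau}
\tau_{r+r'}(G)\leq\tau_r(K)\,\tau_{r'}(G/K).
\end{equation}

\subsection{Fibrations}
A \emph{fibration} of a projective variety $X$ is a dominant rational map $\pi\colon X\dashrightarrow B$ such that $\CC(B)$ is algebraically closed in $\CC(X)$. We allow $\dim B=0$ and $\dim B=\dim X$. By a fiber we mean the closure in $X$ of a general fiber. We say that $\pi$ \emph{refines} a fibration $X\dashrightarrow S$ if $\CC(S)\subset\CC(B)$.

Let a finite group $G$ act on $X$. Then $\pi$ is a \emph{$G$-fibration} if $\CC(B)$ is $G$-stable. Its \emph{kernel} $K_\pi$ is the kernel of $G\to\Bir(B)$. This is the stabilizer of a general fiber, and it acts faithfully on that fiber if $G$ acts faithfully on $X$.

Suppose that $X$ is defined over a countable algebraically closed field $k\subset\CC$. A closed point is \emph{$k$-generic} if it lies on no proper subvariety defined over $k$. The group $\Aut(\CC/k)$ permutes such points transitively.

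\begin{lem}\label{lem-fibration}
Suppose that to each $k$-generic point $x$ we assign a subvariety $Z_x\ni x$. Assume that $Z_{\sigma x}=\sigma Z_x$ for $\sigma\in\Aut(\CC/k)$, and that $Z_y=Z_x$ for all $k$-generic $y\in Z_x$. Then the $Z_x$ are fibers of a fibration defined over $k$.
\end{lem}

\begin{proof}
The Chow point of $Z_x$ is fixed by $\Aut(\CC/k(x))$. Hence there is a rational map $\pi$ over $k$ such that $\pi(x)=[Z_x]$ for all $k$-generic $x$. For $k$-generic $y$, we have $\pi(y)=\pi(x)$ if and only if $y\in Z_x$. The $k$-generic points are dense in $Z_x$ and in every component of $\pi^{-1}(\pi(x))$. So the closure of $\pi^{-1}(\pi(x))$ is $Z_x$.
\end{proof}

\subsection{Pairs and singularities}
By a \emph{polarization} of a projective variety $X$ we mean a positive real multiple $L$ of an ample line bundle $H$. It is a \emph{$G$-polarization} if $H$ is $G$-linearized.

\begin{defin}
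An \emph{$L$-divisor of weight $t$} is a sum $D=\sum c_iD_i$ with $c_i\geq0$, $D_i\in|m_iH|$ and $(\sum c_im_i)H=tL$. It \emph{cuts out} a subvariety $Z\subsetneq X$ if, at the generic point of $Z$, the variety $X$ is smooth, the pair $(X,D)$ is lc, and $Z$ is an lc center. We denote by $w(Z,X)$ the infimum of the weights of the $L$-divisors that cut out $Z$.
\end{defin}

\begin{example}\label{ex-curve}
Take $r$ distinct smooth points on a curve $C$. By Riemann--Roch, they are simultaneously cut out by an $L$-divisor whose weight is arbitrarily close to $r/(L\cdot C)$.
\end{example}

\begin{lem}\label{lem-gluing}
Let $X$ be normal, and let $F\subset X$ satisfy $w(F,X)<t$. Then there is a dense open subset $U\subset F$ with the following property. For every $L$-divisor $D'$ of weight $t'$ on $F$, there is an $L$-divisor of weight less than $t+t'$ on $X$ that cuts out all subvarieties which meet $U$ and are cut out by $D'$.
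\end{lem}

\begin{proof}
By tie-breaking \cite[Proposition~8.7.1]{Ko07}, there are an $L$-divisor $D_1$ of weight less than $t$ and a smooth open subset $X^\circ$ meeting $F$ such that $(X^\circ,D_1)$ is lc with a unique lc place $E$, whose center is $U=F\cap X^\circ$. On a log resolution $\mu\colon W\to X^\circ$, write $K_W+E+B=\mu^*(K_X+D_1)$. Shrinking $X^\circ$, we may assume that $U$ is smooth and that $(E,B|_E)$ is log smooth over $U$. By Serre vanishing, $D'$ is the restriction of an $L$-divisor $D_2$ of weight $t'$ on $X$.

Suppose that $Z$ meets $U$ and is cut out by $D'$. We work over the generic point of $Z$. The coefficients of $B$ are less than $1$. By log smoothness, the sub-pair $(E,B|_E+c\,\mu^*D_2|_E)$ is klt for $0\leq c<1$, and for $c=1$ it has an lc center dominating $Z$.

Take a log resolution of $(X^\circ,D_1+D_2)$ dominating $W$, and let $E'+B_c$ be the log pullback of $D_1+cD_2$, where $E'$ is the strict transform of $E$. For $c<1$, adjunction shows that no component of $B_c$ with coefficient at least $1$ meets $E'$. By connectedness \cite[Theorem~5.48]{KM98}, there is no such component at all. Letting $c\to1$, we see that $(X,D_1+D_2)$ is lc. Finally, some stratum of the coefficient-one part of $B_1|_{E'}$ dominates $Z$. Thus $Z$ is an lc center of $(X,D_1+D_2)$.
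\end{proof}

\begin{lem}\label{lem-nadel}
Let $Y$ be a normal projective variety such that $A=-K_Y$ is $\QQ$-Cartier and ample, and let $L=\lambda A$. If an $L$-divisor $D$ of weight at most $t$ cuts out distinct points $y_1,\dots,y_r$, then the evaluation map $\mathrm H^0(Y,\lfloor t\lambda\rfloor A)\to\CC^r$ at these points is surjective.
\end{lem}

\begin{proof}
Let $\Gamma$ be a general member of an ample linear system with base locus $\{y_1,\dots,y_r\}$. For $0<\eta'\ll\eta\ll1$, each $y_i$ is an isolated point of the non-klt locus of $D'=(1-\eta')D+\eta\Gamma$, and $P=(\lfloor t\lambda\rfloor+1)A-D'$ is ample. Take a log resolution $\mu\colon W\to Y$. By Kawamata--Viehweg vanishing, the subsheaf
\[
\mu_*\mathcal O_W(K_W+\lceil\mu^*P\rceil)\subset\mathcal O_Y(\lfloor t\lambda\rfloor A)
\]
has no first cohomology. Near $y_i$ it is given by the multiplier ideal of $D'$. So each $y_i$ is an isolated point of the support of the quotient, and the claim follows.
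\end{proof}

\subsection{Valuations}\label{subsec-val}
Let $x$ be a smooth point of a variety $F$. Let $\Val_x$ be the set of quasi-monomial valuations of $\CC(F)$ whose center on $F$ contains $x$, including the trivial valuation. Write $a(v)$ for the log discrepancy of $v$.

Take nonzero $f_1,\dots,f_N\in\mathcal O_{F,x}$ and a log resolution of $\sum\ddiv f_i$ near $x$. Every $v\in\Val_x$ has a retraction $v^\circ\in\Val_x$ that is monomial on this resolution. It satisfies $v^\circ(f_i)=v(f_i)$ and $a(v^\circ)\leq a(v)$, with equality only if $v=v^\circ$; see \cite[Sections~4 and~5]{JM12}. The monomial valuations in $\Val_x$ form a finite union of closed cones. On each cone, $a(v)$ and the $v(f_i)$ are linear, and the sets $\{a\leq\mathrm{const}\}$ are compact.

\begin{lem}\label{lem-sum}
For any $v,v'\in\Val_x$, there is $v''\in\Val_x$ such that $a(v'')\leq a(v)+a(v')$ and $v''(f_i)\geq v(f_i)+v'(f_i)$ for all $i$.
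\end{lem}

\begin{proof}
Put $u_i=v(f_i)+v'(f_i)$, and discard the indices with $u_i=0$. If none remain, take the trivial valuation. Otherwise choose rational numbers $0<u_i'\leq u_i$ and an integer $q>0$ such that all $q/u_i'$ are integers. Put $\mathfrak a_i=(f_i^{q/u_i'})$ and $\mathfrak a=\sum\mathfrak a_i$. The summation formula for multiplier ideals \cite{Ta06,JM08} states that
\[
\mathcal J(\mathfrak a^c)=\sum_{c_1+\dots+c_N=c}\mathcal J(\mathfrak a_1^{c_1}\cdots\mathfrak a_N^{c_N}).
\]
If $c<\lct_x(\mathfrak a)$, one of the summands is trivial at $x$. Testing it with $v$ and $v'$ gives $qc\leq\sum qc_iu_i/u_i'\leq a(v)+a(v')$.

Take a divisorial valuation $v''$ that computes $\lct_x(\mathfrak a)$, scaled so that $v''(\mathfrak a)=q$. Then $v''(f_i)\geq u_i'$ and $a(v'')=q\lct_x(\mathfrak a)\leq a(v)+a(v')$. It remains to retract $v''$, let $u_i'\to u_i$, and use compactness.
\end{proof}

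\section{Canonical lc centers}\label{sec-centers}

Let $F$ be a subvariety of dimension $n\geq1$ of a projective space, defined over a countable algebraically closed field $k$. Let $H$ be the hyperplane class, let $R=\bigoplus R_l$ be the homogeneous coordinate ring of $F$, and let $L=tH$ with $t>0$. Fix a large integer $m$ and put $M=m/t$.

For a valuation $v$ and $s\in R_l$, let $v(s)\geq0$ be the value of $v$ on a local equation of $s$. A basis $(s_i)$ of $R_l$ is \emph{adapted} to $v$ if each subspace $\{s\mid v(s)\geq u\}$ is spanned by some of the $s_i$. Using an adapted basis, put
\[
S_l(v)=\sum_ie^{-v(s_i)/M},\qquad \Psi(v)=\log S_m(v)+a(v).
\]
For an arbitrary basis of $R_l$, the same sum is at least $S_l(v)$.

\begin{proposition}\label{prop-center}
Let $m$ be sufficiently large in terms of $F$ and $t$, and let $x\in F$ be $k$-generic. Then $\Psi$ attains its minimum on $\Val_x$, and all minimizers have the same center $Z_x$. Moreover:
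\begin{enumerate}
\item $Z_y=Z_x$ for every $k$-generic $y\in Z_x$;
\item if $Z_x\neq F$, then $Z_x$ is cut out by an $L$-divisor of weight $1$;
\item if $j=\dim Z_x\geq1$, then $L^j\cdot Z_x\leq2^{n+1}(8j)^j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Below, $o(1)$ tends to zero as $m\to\infty$, uniformly in $v$ and $x$.

\emph{Step 1. Existence.} We minimize $\log\sum e^{-v(s_i)/M}+a(v)$ over all bases $(s_i)$ of $R_m$ and all $v\in\Val_x$. For a fixed basis, we may restrict to the cones of Section~\ref{subsec-val}. The function is at least $a(v)$, because some $s_i$ does not vanish at $x$. So the minimum is attained for each basis. The variety of bases has a finite stratification such that the divisors $\sum\ddiv s_i$ admit a simultaneous log resolution over each stratum. Hence only finitely many systems of cones and linear functions occur, and the overall minimum is attained.

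The minimum is the same for all $k$-generic points, since they are conjugate. From now on, $v$ is a minimizer and $Z$ is its center. Then $v$ also minimizes $\Psi$ on $\Val_y$ for every $k$-generic $y\in Z$.

\emph{Step 2. An lc pair.} For any basis $(s_i)$ of $R_m$ adapted to $v$, put
\[
p_i=\frac{e^{-v(s_i)/M}}{S_m(v)},\qquad D=\frac1M\sum_ip_i\ddiv s_i .
\]
This is an $L$-divisor of weight $1$. Let $y\in Z$ be $k$-generic, and let $v'\in\Val_y$. Lemma~\ref{lem-sum}, applied to $v$ and $\eta v'$ with $\eta\geq0$, gives
\[
\Psi(v)\leq\log\sum_ie^{-(v(s_i)+\eta v'(s_i))/M}+a(v)+\eta\,a(v').
\]
Equality holds at $\eta=0$. We differentiate there, and we also differentiate $\Psi(cv)$ at $c=1$. The result is
\begin{equation}\label{eq-lc}
v'(D)\leq a(v')\quad\text{for all }v'\in\Val_y,\qquad v(D)=a(v).
\end{equation}
So $(F,D)$ is lc at $y$, and $v$ equals its retraction to a log resolution of $D$. Thus $D$ cuts out $Z$ if $Z\neq F$.

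\emph{Step 3. An upper bound for $S_{2m}$.} Let $P$ be a polynomial ring in $n+1$ variables. The Hilbert function $h$ of any graded quotient of $P$ satisfies
\[
(l+1)h(l+1)\leq(l+n+1)h(l).
\]
Indeed, we may pass to an initial ideal and count the pairs of standard monomials $(x^\alpha,x^\alpha/x_i)$ with weight $\alpha_i$. Hence $h(l)/\binom{l+n}{n}$ is nonincreasing.

By Noether normalization, $R$ is a finite module over such a ring $P$, generated in degrees at most some $l_0$. For every homogeneous ideal $I$, the module $R/I$ has a filtration by cyclic $P$-modules generated in degrees at most $l_0$. Therefore $\dim(R/I)_{2m}\leq(2^n+o(1))\dim(R/I)_m$, uniformly in $I$. If $I_u$ is the ideal spanned by the forms with $v(s)>Mu$, then $S_l(v)=\int_0^\infty\dim(R/I_u)_l\,e^{-u}du$. So
\begin{equation}\label{eq-upper}
S_{2m}(v)\leq(2^n+o(1))\,S_m(v).
\end{equation}

\emph{Step 4. The degree of $Z$.} Assume that $j=\dim Z\geq1$. On some log resolution, $v$ is monomial with positive weights along a stratum $T$ that dominates $Z$. Choose a very general point $p\in T$, and let $y\in Z$ be its image. Then $y$ is $k$-generic in $F$, the variety $Z$ is smooth at $y$, and $T\to Z$ is smooth at $p$.

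Let $z_1,\dots,z_r$ be local equations of the divisors that define $T$. Let $y_1,\dots,y_j$ be functions on $F$ that restrict to local coordinates on $Z$ centered at $y$. Complete these to a system of coordinates at $p$. Given $s\neq0$, consider the terms of least $v$-weight in its expansion at $p$. Let $\beta(s)\in\ZZ_{\geq0}^j$ be the least exponent of $(y_1,\dots,y_j)$ in these terms, for the graded lexicographic order. Then $\nu=(v,\beta)$ is a valuation for the lexicographic order on pairs.

Choose a basis $(s_i)$ of $R_m$ adapted to $\nu$. It is also adapted to $v$. Let $v_\eta\in\Val_y$ be the monomial valuation obtained from $v$ by giving $y_1,\dots,y_j$ the weight $\eta$. Write $|\cdot|$ for the $\ell^1$-norm. For small $\eta>0$,
\[
v_\eta(s_i)=v(s_i)+\eta|\beta(s_i)|,\qquad a(v_\eta)=a(v)+j\eta .
\]
Now \eqref{eq-lc} gives $\sum p_i|\beta(s_i)|\leq jM$. So the set $J=\{i\mid|\beta(s_i)|\leq2jM\}$ satisfies $\sum_{i\in J}p_i\geq1/2$.

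On the forms $s\in R_m$ with $v(s)=0$, the function $\beta$ is the leading exponent of $s|_Z$. So it takes exactly $h_Z(m)$ values on them, where $h_Z$ is the Hilbert function of $Z$. Let $\Lambda$ be a maximal set of such values with pairwise distances greater than $4jM$. An $\ell^1$-ball of radius $4jM$ contains $(1+o(1))(8jM)^j/j!$ lattice points. Hence
\[
|\Lambda|\geq(1-o(1))\,\frac{j!\,h_Z(m)}{(8jM)^j}.
\]
For $\alpha\in\Lambda$, choose $t_\alpha\in R_m$ with $\nu(t_\alpha)=(0,\alpha)$. The products $s_it_\alpha$ with $i\in J$ and $\alpha\in\Lambda$ have linearly independent images in the associated graded space of $R_{2m}$ with respect to $\nu$. For fixed $\alpha$, this holds because $\nu$ is a valuation. For distinct $\alpha$, the values of $\beta$ are distinct. Thus $S_{2m}(v)\geq|\Lambda|\,S_m(v)/2$. Together with \eqref{eq-upper}, this gives
\[
h_Z(m)\leq(\delta+o(1))\,\frac{m^j}{j!},\qquad\text{where }\delta=2^{n+1}(8j/t)^j.
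\]

Suppose that $\deg Z\geq\delta_0=\lfloor\delta\rfloor+1$. Projecting $Z$ birationally onto a hypersurface in $\PP^{j+1}$, we get
\[
h_Z(m)\geq\binom{m+j+1}{j+1}-\binom{m-\delta_0+j+1}{j+1}=(\delta_0+o(1))\frac{m^j}{j!}.
\]
This is impossible for large $m$. So $\deg Z\leq\delta$, which is the inequality in (3).

\emph{Step 5. Uniqueness of the center.} By Step~4, we may assume that $m\geq\deg Z$ for every minimizer. Then $Z$ is the common zero set of the forms $s\in R_m$ with $v(s)>0$.

Let $v'\in\Val_x$ be another minimizer, and choose a basis $(s_i)$ of $R_m$ adapted to both $v$ and $v'$. Apply Lemma~\ref{lem-sum} to $v/2$ and $v'/2$. By the Cauchy--Schwarz inequality, the resulting valuation satisfies
\[
\Psi(v'')\leq\log\sum_ie^{-(v(s_i)+v'(s_i))/2M}+\frac{a(v)+a(v')}2\leq\frac{\Psi(v)+\Psi(v')}2 .
\]
Equality must hold, so $v(s_i)-v'(s_i)$ does not depend on $i$. Both valuations have minimum $0$ on the basis, so $v(s_i)=v'(s_i)$ for all $i$. Hence the centers coincide. Assertion (1) now follows from the end of Step~1.
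\end{proof}

\section{Invariant fibrations}\label{sec-fibrations}

In this section, we iterate Proposition~\ref{prop-center}. The group need not be abelian, and the action need not be faithful.

\begin{thm}\label{thm-flag}
Let a finite group $G$ act on a normal projective variety $X$ with a $G$-polarization $L$. Let $f\colon X\to S$ be a $G$-equivariant contraction whose general fiber has dimension $n\geq2$, and let $0<\gamma_2\leq\dots\leq\gamma_n$. Assume that
\[
L^j\cdot F\geq\gamma_j^j
\]
whenever $F$ is a fiber of dimension $j\geq2$ of a $G$-fibration refining $f$. Then there is a $G$-fibration refining $f$ whose very general fiber $C$ has dimension at most $1$ and satisfies
\[
w(C,Y)\leq132\sum_{j=2}^n\frac1{\gamma_j},
\]
where $Y$ is the fiber of $f$ containing $C$.
\end{thm}

\begin{proof}
Embed $X$ equivariantly into a projective space by a multiple of $L$. Choose a countable algebraically closed field $k$ of definition for all the data. We construct $G$-fibrations $\pi_0=f,\pi_1,\dots$ over $k$, each refining the previous one, with fibers of dimension $n_0=n,n_1,\dots$.

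Suppose that $\pi_i$ is given and $n_i\geq2$. Let $j_i$ maximize $j/\gamma_j$ in the range $n_i/2<j\leq n_i$, and put $t_i=33j_i/\gamma_{j_i}$. Let $F$ be the fiber of $\pi_i$ through a $k$-generic point $x$. The $k$-generic points of $X$ that lie on $F$ are exactly the points of $F$ that are generic over the algebraic closure of $k(\pi_i(x))$. Apply Proposition~\ref{prop-center} to $F$ and $t_iL$. All these fibers are conjugate, so we can use the same $m$ for all of them.

We obtain subvarieties $Z_x\subset F$. Their construction commutes with $\Aut(\CC/k)$ and with $G$. By Lemma~\ref{lem-fibration}, they are the fibers of a $G$-fibration $\pi_{i+1}$. If $j=n_{i+1}>n_i/2$, then $n_i+1\leq2j$, and
\[
(33j)^j\leq(t_iL)^j\cdot Z_x\leq2^{n_i+1}(8j)^j\leq(32j)^j,
\]
which is absurd. Hence $n_{i+1}\leq n_i/2$ and $w(Z_x,F)\leq t_i$.

The number $w(Z_x,Y)$ does not depend on the $k$-generic point $x$, and such points are dense in $F$. So Lemma~\ref{lem-gluing} gives $w(Z_x,Y)\leq t_0+\dots+t_i$ by induction. We stop when the fibers have dimension at most $1$.

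It remains to estimate $\sum t_i$. We have $j_i\geq2$, and by monotonicity
\[
\frac{j_i}{\gamma_{j_i}}\leq2\sum_{j_i/2<l\leq j_i}\frac1{\gamma_l}.
\]
Since $j_{i+2}\leq n_i/4<j_i/2$, every $l$ occurs in at most two of these sums. Therefore $\sum t_i\leq132\sum_{l\geq2}1/\gamma_l$.
\end{proof}

\section{Elements close to the identity}\label{sec-short}

Let a finite abelian group $K$ act faithfully on a projective variety $F$ of dimension $j\geq1$ with a $K$-polarization $L$, which is a multiple of a line bundle $H$. We say that an eigenfunction $\varphi\in\CC(F)^\times$ has \emph{height at most $h$} if, for some positive integers $q$ and $l$ with $lH\leq qhL$, the function $\varphi^q$ is a ratio of two $K$-invariant sections of $lH$.

\begin{proposition}\label{prop-short}
Assume that $L^j\leq|K|$, and that there are $j$ algebraically independent eigenfunctions of height at most $1/3$. Then there is a nontrivial element $g\in K$ with the following property. For every eigenfunction $\varphi$ of height at most $h$, we have $g^*\varphi=e^{2\pi\sqrt{-1}\theta}\varphi$ for some $\theta\in\RR$ with $|\theta|\leq8h/\pi$.
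\end{proposition}

\begin{proof}
Let $x_1,\dots,x_j$ be the given eigenfunctions. Extend the lexicographic monomial valuation of $\CC(x_1,\dots,x_j)$ to a valuation $\nu$ of $\CC(F)$. Its residue field is $\CC$. Its value group $N$ is free of rank $j$, and the $\nu(x_i)$ are linearly independent. Let $N'\subset N$ be the value group of $\CC(F)^K$.

By ramification theory in residue characteristic zero \cite[Chapter~VI, \S12]{ZS60}, the inertia subgroup of $\nu$ in $K$ is identified with $\Hom(N/N',\CC^\times)$. An element $g$ corresponds to the character that sends $\nu(\varphi)$ to the residue of $g^*\varphi/\varphi$.

Let $\Delta\subset N'\otimes\RR$ be the Newton--Okounkov body, with respect to $\nu$, of the polarization induced by $L$ on $F/K$. We normalize volume by the lattice $N'$. By \cite{KK12},
\[
j!\vol\Delta=L^j/|K|\leq1.
\]
Put $Q=\Delta-\Delta$. An eigenfunction $\varphi$ of height at most $h$ satisfies $\nu(\varphi)\in hQ$.

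We now use a standard estimate for the lattice width, cf.\ \cite{ABT16}. The Rogers--Shephard inequality \cite{RS57} gives $\vol Q\leq4^j\vol\Delta$. Kuperberg's inequality \cite{Ku08} gives $\vol Q\cdot\vol Q^\circ\geq\pi^j/j!$ for the polar body $Q^\circ$. Hence $\frac8\pi Q^\circ$ has volume at least $2^j$. By Minkowski's theorem, there is a nonzero $\ell\in\Hom(N',\ZZ)$ with $|\ell|\leq8/\pi$ on $Q$.

Let $g$ correspond to the character $e^{2\pi\sqrt{-1}\ell}$ of $N/N'$. Then we may take $\theta=\ell(\nu(\varphi))$. For some $i$ we have $0<|\ell(\nu(x_i))|\leq8/(3\pi)<1$, so $g$ is nontrivial.
\end{proof}

\section{Group action on curves}\label{sec-curves}

Put $t_*=8\cdot10^{-4}$.

\begin{proposition}\label{prop-curve}
Let $Y$, $A$ and $L=\lambda A$ be as in Lemma~\ref{lem-nadel}. Let a finite abelian group $K\subset\Aut(Y)$ preserve a curve $C\subset Y$ and act faithfully on it. Assume that
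\[
w(C,Y)<t_*,\qquad10^4\leq|K|\leq L\cdot C<10|K|.
\]
Then $C$ is rational.
\end{proposition}

\begin{proof}
Put $u=t_*L\cdot C$, so that $8\leq u<|K|/125$. Put $r=\lfloor3u\rfloor$. By Example~\ref{ex-curve} and Lemma~\ref{lem-gluing}, there is an $L$-divisor on $Y$ of weight at most $4t_*$ that cuts out $r$ general points of $C$. By Lemma~\ref{lem-nadel}, the restriction of $\mathrm H^0(Y,\lfloor4t_*\lambda\rfloor A)$ to $C$ has dimension at least $r$.

On the normalization $\widetilde C$, we obtain a $K$-invariant linear series whose moving part has degree $\delta\leq4u$. Since $r>\delta/2+1$, it is nonspecial by Clifford's theorem. So the genus of $\widetilde C$ satisfies
\[
g(\widetilde C)\leq\delta-r+1\leq u+2 .
\]
Then $84(g(\widetilde C)-1)<|K|$, and the Hurwitz bound gives $g(\widetilde C)\leq1$.

Suppose that the genus is $1$. The translations in $K$ form a subgroup of index at most $6$ that acts freely on $\widetilde C$. The polar divisor of an eigenfunction is invariant, so every nonconstant eigenfunction has degree at least $|K|/6$. However, the ratio of two independent eigenvectors of our series is a nonconstant eigenfunction of degree at most $4u<|K|/6$. This contradiction proves the claim.
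\end{proof}

\begin{lem}\label{lem-conic}
Let $G\subset\Aut(X)$ be a finite abelian group, and let $\pi\colon X\dashrightarrow B$ be a $G$-fibration whose fibers are rational curves. If $|K_\pi|>4$, then $K_\pi$ is cyclic and $\CC(X)=\CC(B)(x)$ for an eigenfunction $x$ of $G$.
\end{lem}

\begin{proof}
The group $K_\pi$ acts faithfully on the smooth model of the generic fiber, which is a conic over $\CC(B)$. Being abelian of order greater than $4$, it is cyclic. A generator has two geometric fixed points, with multipliers $\zeta$ and $\zeta^{-1}$. These are distinct complex numbers, so each point is defined over $\CC(B)$ and is preserved by $G$. The functions whose divisor on the conic is the difference of these points, together with $0$, form a $G$-stable vector space. Take for $x$ any eigenvector in it.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

The following form of Theorem~\ref{thm-main} is stronger and is suited to induction.

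\begin{thm}\label{thm-induction}
Let $X$ be a rationally connected variety of dimension $n$, and let $G\subset\Bir(X)$ be a finite abelian group. Let $0<b_1\leq\dots\leq b_n$ be real numbers such that
\[
\sum_{i=1}^n\frac1{b_i}\leq10^{-12},\qquad\tau_{n-j}(G)\geq b_1\cdots b_j\quad\text{for }1\leq j\leq n.
\]
Then the action of $G$ is diagonalizable.
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Regularize the action and run the equivariant minimal model program \cite{BCHM10,Pr21}. We may then assume that there is a $G\QQ$-Mori fiber space $f\colon X\to S$. Let $Y$ be a very general fiber of $f$. It is a Fano variety of positive dimension. Put $A=-K_Y$.

\emph{Step 1. Kernels of fibrations.} Let $X\dashrightarrow B$ be a $G$-fibration with kernel $K$ and fibers of dimension $j$. We claim that
\begin{equation}\label{eq-kernel}
\tau_r(K)\geq b_1\cdots b_{j-r}\qquad\text{for }0\leq r<j.
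\end{equation}
For $j=n$, this is the hypothesis. Suppose that it fails for some $j<n$. By \eqref{eq-tau}, for $0\leq i\leq n-j$ we have
\[
\tau_{n-j-i}(G/K)\geq\frac{\tau_{n-j-i+r}(G)}{\tau_r(K)}>b_{j-r+1}\cdots b_{j-r+i}.
\]
The variety $B$ is rationally connected of dimension $n-j$. The inequalities with $i\geq1$ and the induction hypothesis show that the action of $G/K$ on $B$ is diagonalizable. So $\tau_{n-j}(G/K)=1$, contrary to the inequality with $i=0$. This proves \eqref{eq-kernel}. In particular, $|K|\geq b_1\geq10^{12}$ whenever $j\geq1$.

\emph{Step 2. Reduction to finding rational curves.} Suppose that there is a $G$-fibration $\pi\colon X\dashrightarrow B$ whose fibers are rational curves. By Lemma~\ref{lem-conic}, the group $K_\pi$ is cyclic and $\CC(X)=\CC(B)(x)$ for an eigenfunction $x$. By \eqref{eq-tau}, we have $\tau_{n-1-j}(G/K_\pi)\geq\tau_{n-j}(G)$ for $1\leq j\leq n-1$. So the action on $B$ is diagonalizable by induction, and hence so is the action on $X$.

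It remains to find such a fibration. If $\dim Y=1$, we take $f$. So assume that $\dim Y\geq2$.

\emph{Step 3. The polarization.} Choose a $G$-polarization $L$ of $X$ such that $L|_Y=\lambda A$ for some $\lambda>0$. Consider all $G$-fibrations $\pi$ that refine $f$ and have fibers $F$ of positive dimension $j$. The numbers $(L^j\cdot F/|K_\pi|)^{1/j}$ attain a positive minimum, because degrees with respect to an ample line bundle are positive integers. We rescale $L$ so that this minimum is $1$. Thus
\begin{equation}\label{eq-normalization}
L^j\cdot F\geq|K_\pi|
\end{equation}
for all such $\pi$, with equality for some fibration $\pi_0$. Put $V=\mathrm H^0(Y,\lfloor0.11\lambda\rfloor A)$. The kernel $K_f$ acts on $V$.

\emph{Step 4. Cyclic quotients.} Let $g\in K_f$. We claim that one of the following holds:
\begin{enumerate}
\item[(a)] there is a $G$-fibration of $X$ whose fibers are rational curves;
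\item[(b)] every character of $\langle g\rangle$ occurs in $V$.
\end{enumerate}

Put $X'=X/\langle g\rangle$ and $Y'=Y/\langle g\rangle$, and let $L'$ be the $G$-polarization of $X'$ whose pullback is $L$. Consider a $G$-fibration of $X'$ that refines $X'\to S$ and has fibers $F'$ of dimension $j\geq1$. The components $F$ of their preimages are the fibers of a $G$-fibration $\pi$ of $X$, and
\begin{equation}\label{eq-quotient}
L^j\cdot F=|K_\pi\cap\langle g\rangle|\;(L')^j\cdot F'.
\end{equation}
For $j\geq2$, the inequalities \eqref{eq-normalization} and \eqref{eq-kernel} give
\[
(L')^j\cdot F'\geq\tau_1(K_\pi)\geq b_1\cdots b_{j-1}.
\]

The numbers $\gamma_j=(b_1\cdots b_{j-1})^{1/j}$ are nondecreasing. Apply Carleman's inequality $\sum_j(a_1\cdots a_j)^{1/j}\leq e\sum_ja_j$ to the sequence $b_1^{-1/2},b_1^{-1/2},b_2^{-1},b_3^{-1},\dots$. It gives
\[
132\sum_{j\geq2}\frac1{\gamma_j}\leq132\,e\,(2\cdot10^{-6}+10^{-12})<t_*.
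\]
By Theorem~\ref{thm-flag}, there is a $G$-fibration of $X'$ whose very general fiber $C'\subset Y'$ has dimension at most $1$ and satisfies $w(C',Y')<t_*$.

Suppose first that $C'$ is a curve with $L'\cdot C'<10$. Let $C\subset Y$ be a component of its preimage, and let $\pi$ be the corresponding $G$-fibration of $X$. The map $Y\to Y'$ is \'etale at the generic point of $C$, so $w(C,Y)<t_*$. By Step~1, \eqref{eq-normalization} and \eqref{eq-quotient}, we have $10^{12}\leq|K_\pi|\leq L\cdot C<10|K_\pi|$. So $C$ is rational by Proposition~\ref{prop-curve}, and (a) holds.

Otherwise $C'$ is a point or a curve with $L'\cdot C'\geq10$. By Example~\ref{ex-curve} and Lemma~\ref{lem-gluing}, a very general point of $Y'$ is cut out by an $L'$-divisor of weight less than $0.11$. Its pullback cuts out all points of a free $\langle g\rangle$-orbit on $Y$. By Lemma~\ref{lem-nadel}, the space $V$ maps onto the regular representation of $\langle g\rangle$. So (b) holds.

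\emph{Step 5. Conclusion.} By Step~2, it is enough to derive a contradiction from the assumption that (b) holds for all $g\in K_f$.

First, $V$ defines a generically finite map on $Y$. Indeed, the same multiple of the anticanonical class on the generic fiber of $f$ defines, after Stein factorization, a $G$-fibration of $X$ that refines $f$. If its fibers had positive dimension, its kernel would contain a nontrivial element $g$ by Step~1. This element would act on $V$ by a scalar, contrary to (b).

Now let $F\subset Y$ be a general fiber of $\pi_0$, and put $j=\dim F$ and $K=K_{\pi_0}$. Then $L^j\cdot F=|K|$. Choose a basis of $V$ consisting of eigenvectors of $K$. Their ratios restrict to eigenfunctions on $F$ of height at most $0.11$. By generic finiteness, $j$ of these are algebraically independent. Let $g\in K$ be the element given by Proposition~\ref{prop-short}. All its eigenvalues on these ratios have the form $e^{2\pi\sqrt{-1}\theta}$ with
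\[
|\theta|\leq0.88/\pi<1/3.
\]
Let $q\geq2$ be the order of $g$. By (b), every $q$-th root of unity occurs among these eigenvalues. This includes the one with $\theta=\lfloor q/2\rfloor/q\in[1/3,1/2]$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} and Corollary~\ref{cor-rank}]
Apply Theorem~\ref{thm-induction} with $b_i=d_{s-n+i}$. A group that acts faithfully and diagonally on $\PP^n$ has rank at most $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-power}]
For $G=(\ZZ/d)^s$ and $1\leq j\leq n$, we have $\tau_{n-j}(G)=d^{s-n+j}\geq d^{sj/n}$. If $d^{s/n}\geq10^{12}n$, then Theorem~\ref{thm-induction} with $b_i=d^{s/n}$ gives $s\leq n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cremona}]
The group $G$ acts diagonally on $\PP^n$, so the first assertion follows from Theorem~\ref{thm-main}. By the same theorem, every subgroup of $\Cr_n(\CC)$ isomorphic to $G$ is conjugate to a subgroup of the diagonal torus. By the Smith normal form, isomorphic finite subgroups of the torus are conjugate under $\mathrm{GL}_n(\ZZ)\subset\Cr_n(\CC)$.
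\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[ABT16]{ABT16} J.\,C.~\'Alvarez Paiva, F.~Balacheff, K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. \textbf{301} (2016).

\bibitem[AS95]{AS95} U.~Angehrn, Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

\bibitem[B21]{B21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bl07]{Bl07} J.~Blanc, \emph{Finite abelian subgroups of the Cremona group of the plane}, C. R. Math. Acad. Sci. Paris \textbf{344} (2007).

\bibitem[BLXZ23]{BLXZ23} H.~Blum, Y.~Liu, C.~Xu, Z.~Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi \textbf{11} (2023).

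\bibitem[DS20]{DS20} R.~Dervan, G.~Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. \textbf{116} (2020).

\bibitem[HL24]{HL24} J.~Han, C.~Li, \emph{Algebraic uniqueness of K\"ahler--Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. \textbf{28} (2024).

\bibitem[HK03]{HK03} J.-M.~Hwang, J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Is80]{Is80} V.~Iskovskikh, \emph{Birational automorphisms of three-dimensional algebraic varieties}, J. Soviet Math. \textbf{13} (1980).

\bibitem[JM12]{JM12} M.~Jonsson, M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[JM08]{JM08} S.-Y.~Jow, E.~Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[KL88]{KL88} R.~Kannan, L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988).

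\bibitem[KK12]{KK12} K.~Kaveh, A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[Ko07]{Ko07} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KZ24]{KZ24} J.~Koll\'ar, Z.~Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem[Ku08]{Ku08} G.~Kuperberg, \emph{From the Mahler conjecture to Gauss linking integrals}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem[Lo24]{Lo24} K.~Loginov, \emph{Finite abelian groups acting on rationally connected threefolds I: Groups of product type}, arXiv:2408.11645.

\bibitem[Lo26a]{Lo26a} K.~Loginov, \emph{Actions of $(\ZZ/4)^4$ on rationally connected threefolds}, arXiv:2607.23587.

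\bibitem[Lo26b]{Lo26b} K.~Loginov, \emph{Finite abelian groups acting on rationally connected threefolds III: Classification}, arXiv:2611.28885.

\bibitem[LPZ25]{LPZ25} K.~Loginov, A.~Pinardin, Z.~Zhang, \emph{Finite abelian groups acting on rationally connected threefolds II: groups of K3 type}, arXiv:2509.02531.

\bibitem[Mo20]{Mo20} J.~Moraga, \emph{Kawamata log terminal singularities of full rank}, preprint (2020).

\bibitem[Pr21]{Pr21} Yu.~Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys \textbf{76} (2021).

\bibitem[Pu89]{Pu89} A.~Pukhlikov, \emph{Birational automorphisms of a double space and a double quadric}, Math. USSR-Izv. \textbf{32} (1989).

\bibitem[RR23]{RR23} V.~Reis, T.~Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, Proc. FOCS 2023.

\bibitem[RS57]{RS57} C.\,A.~Rogers, G.\,C.~Shephard, \emph{The difference body of a convex body}, Arch. Math. \textbf{8} (1957).

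\bibitem[Ta06]{Ta06} S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006).

\bibitem[XZ21]{XZ21} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\bibitem[Xu18]{Xu18} J.~Xu, \emph{Finite $p$-groups of birational automorphisms and characterizations of rational varieties}, preprint (2018).

\bibitem[ZS60]{ZS60} O.~Zariski, P.~Samuel, \emph{Commutative algebra, Vol.~II}, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
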